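\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bPsi}{{\mathbf \Psi}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\theoremstyle{plain}
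\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{(Co)framed sheaves and instantons of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth projective surface. We show that, for coprime rank and degree, the gauge theoretical Donaldson invariants of $S$ of any rank are integrals over the virtual classes of moduli spaces of stable sheaves. By comparing framed and coframed sheaves on a curve in $S$ we then extend Mu\~noz's result on the top eigenvalue in the Floer homology of $S^1\times\Sigma$ to all ranks. This implies a non-vanishing theorem for symplectic 4-manifolds. It also implies that a principal bundle with compact connected semisimple structure group on a closed oriented 3-manifold has a flat connection if and only if it is trivial on every embedded 2-sphere.
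\end{abstract}

\maketitle

\section{Introduction}

Let $r\ge2$ be an integer. For a manifold $X$ we denote by $\bA(X)$ the free graded commutative $\bC$-algebra on symbols
$$
\mu_j(\gamma),\qquad 2\le j\le r,\quad \gamma\in H_i(X;\bC),\quad i\le2,
$$
which are linear in $\gamma$ and of degree $2j-i$. Given a family $\bE$ of bundles or sheaves of rank $r$ on $X$, we interpret $\mu_j(\gamma)$ as the class $c_j(\bE\otimes(\det\bE)^{-1/r})/\gamma$ on the base of the family.

Now let $S$ be a smooth connected complex projective surface, $H$ an ample class and $\Lambda$ a line bundle with $\Lambda\cdot H$ prime to $r$. There are two linear forms on $\bA(S)$:

(a) the Donaldson invariant $q_{S,\Lambda}$ of rank $r$, which counts solutions of the perturbed anti-self-duality equation for a K\"ahler metric in the class $H$ (see \cite{Kr}, \cite{DX});

(b) the integral $\la\ \cdot\ \ra_\Lambda$ over the virtual classes of the moduli spaces of $H$-stable torsion free sheaves of rank $r$ and determinant $\Lambda$ (see \cite{Moc}).

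\noindent
In both cases we sum over $c_2$, and in (a) we use the complex orientations. Our first result is

\begin{thm}\label{A}
$q_{S,\Lambda}(z)=\la z\ra_\Lambda$ for all $z\in\bA(S)$.
\end{thm}

Thus instantons may be counted by means of sheaves even when the moduli spaces are obstructed and bubbling occurs. In particular, for $p_g>0$ the numbers in (b) are, up to sign, invariants of the oriented smooth manifold $S$ and the class $c_1(\Lambda)$.

We apply this to $S=\Sigma\times\bP^1$, where $\Sigma$ is a curve of genus $g\ge2$. Let $d$ be prime to $r$, and let $\bV$ be the instanton Floer homology of $S^1\times\Sigma$ for the pullback of a bundle of rank $r$ and degree $d$ on $\Sigma$. This is a finite dimensional $\bA(\Sigma)$-module. Put
$$
P(x):=x^r+\sum_{j=2}^r(-1)^j\mu_j(\pt)x^{r-j},
$$
and define $P_0\in\bC[x]$ by $P_0(y-y^{-1})=y^r+(-y)^{-r}$. Let $\bV_0\subset\bV$ be the simultaneous generalized eigenspace of the $\mu_j(\pt)$ for the eigenvalues given by $P=P_0$.

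\begin{thm}\label{B}
(a) Every eigenvalue of $\mu_2(\Sigma)$ on $\bV_0$ has the form
$$
2\sum_{j=1}^{r-1}m_j\sin(\pi j/r),\qquad m_j\in\bZ,\quad |m_j|\le g-1.
$$

(b) The largest of these numbers, $(2g-2)\cot(\pi/2r)$, is an eigenvalue. On its generalized eigenspace in $\bV_0$ every element of $\bA(\Sigma)$ acts as a scalar.
\end{thm}

From this we deduce the two main topological results of the paper.

\begin{thm}\label{C}
Let $X\to S^2$ be a Lefschetz fibration with $b^+(X)\ge2$, with connected fibre $F$ of genus at least $2$ and with non-separating vanishing cycles. If $c\in H^2(X;\bZ)$ and $c\cdot F$ is prime to $r$, then the rank $r$ invariant $q_{X,c+iF}$ is non-zero for some $i\in\bZ$. In particular, every closed symplectic 4-manifold with $b^+\ge2$ has a blow-up with non-zero Donaldson invariants of every rank.
\end{thm}

\begin{thm}\label{D}
Let $Y$ be a closed oriented 3-manifold and $G$ a compact connected semisimple Lie group. A principal $G$-bundle on $Y$ admits a flat connection if and only if its restriction to every embedded 2-sphere is trivial.
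\end{thm}

For instance, on an irreducible 3-manifold every such bundle is flat.

Our starting point is the paper \cite{FL} of Flenner and L\"ubke. They construct moduli spaces of simple \emph{framed} sheaves $\cE\to\cF$ and \emph{coframed} sheaves $\cF\to\cE$, in order that gauge theoretical invariants can be computed by complex geometry. For this one must identify virtual classes as well as moduli spaces. Okonek and Teleman \cite{OT} proposed this as a general property of Kobayashi--Hitchin correspondences.

For $r=2$ and large $c_2$, Theorem \ref{A} goes back to Donaldson, Li and Morgan \cite{Do1}, \cite{Li}, \cite{Mor}. The idea of reducing to large $c_2$ by blowing up many points is taken from G\"ottsche, Nakajima and Yoshioka \cite{GNY1}, \cite{GNY2}. Together with the virtual blow-up formula of Kuhn and Tanaka \cite{KT} it settles the case $r=2$. The topological invariance of the virtual numbers in general is mentioned as open in \cite{Ms}.

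Theorem \ref{B} is due to Mu\~noz \cite{Mu} for $r=2$, and to Daemi and Xie \cite{DX} and Daemi, Iida and Scaduto \cite{DIS} for $r=3$. The non-vanishing theorem in rank two is due to Kronheimer and Mrowka and to Sivek, see \cite{Si}. Theorem \ref{D} was proved for $SO(3)$ by Kronheimer and Mrowka \cite{KM1}, \cite{KM2}, whose passage from four to three dimensions we use, and for $PU(3)$ in \cite{DIS}. To our knowledge Theorems \ref{B}--\ref{D} are new for every $r\ge4$. We do not treat the finer question of \cite{DX} on representations of knot groups with prescribed meridian.

In Sect.\ 2 we collect the facts on sheaves and instantons that we need. The central step is in Sect.\ 3. An elementary modification along a curve can be described by a framed sheaf on the curve, and also by a coframed one. Comparing the dimensions of the two descriptions gives a deformation of Mumford's relations. In Sects.\ 4--6 we prove the four theorems.

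\section{Preparations}

Besides ample classes we admit two kinds of nef classes $H$: the pullback of an ample class under the blow-up of distinct points, and the fibre class of a fibration with connected fibres. We always assume that $\Lambda\cdot H$ is prime to $r$. For bounded $c_2$, slope stability for $H$ is equivalent to stability, and to semistability, for ample classes $kH+H_0$ with $H_0$ fixed and $k\gg0$ \cite[4.C, 5.3]{HL}. So the $H$-stable torsion free sheaves of rank $r$, determinant $\Lambda$ and $c_2=n$ have a projective fine moduli scheme $M_n$. Its virtual dimension is
$$
v(n)=2rn-(r-1)\Lambda^2-(r^2-1)\chi(\cO_S),
$$
and it is empty for $n\ll0$.

In this section and the next we work with the quasi-smooth derived stack $\cM_n$ of such sheaves $\cE$ together with an isomorphism $\det\cE\cong\Lambda$, see \cite{STV}. This only divides all integrals by $r$. The universal sheaf $\bE$ then has determinant $\Lambda$. We use that virtual classes are compatible with pullback along quasi-smooth maps, and that such pullbacks commute with proper pushforward \cite{Man}, \cite{Kh}.

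Let $\bD(X)$ be defined like $\bA(X)$, but with all $j\ge2$. Then $\la z\ra=\la z\ra_\Lambda$ makes sense for $z\in\bD(S)$, and so for $z\in\bD(U)$ if $U\subset S$.

For a perfect complex $W$ of rank $k$ put $e_x(W):=\sum c_i(W)x^{k-i}$. For a Laurent series in $1/x$ we write $\Res$ for the coefficient of $x^{-1}$, and a prime for $d/dx$. If $W$ is a complex of amplitude $[0,1]$ on a quasi-smooth stack $B$, $\pi:\bP(W)\to B$ is the derived bundle of lines in $W$ and $\xi=c_1(\cO(1))$, then
\begin{equation}\label{segre}
\pi_*(\xi^j\cap[\bP(W)]^\vir)=\Res\bigl(x^j/e_x(W)\bigr)\cap[B]^\vir.
\end{equation}
Indeed, for $W=[W_0\to W_1]$ it is the zero locus of a section of $W_1(1)$ on $\bP(W_0)$.

We put $\sigma:=(-1)^r$ and $\bw(x):=e_x(\bE^\vee\otimes\Lambda^{1/r})$. The restriction of $\bw$ to a point or smooth curve $T\subset S$ is a series with coefficients in $\bD(T)\otimes H^*(T)$. For a point we denote it by $w$; its polynomial part is $P$. The following lemma is a global form of Nekrasov's $qq$-character identity \cite{Nk}. The correspondence in its proof is that of \cite{Ne}.

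\begin{lem}\label{point}
Let $R$ be a K\"unneth component, over $T$, of the coefficient of a negative power of $x$ in
$$
\bw(x+K_S)+\sigma/\bw(x).
$$
Then $\la Rz\ra=0$ for all $z\in\bD(S\setminus T)$.
\end{lem}

\begin{proof}
Let $Z$ be the derived stack of exact sequences $0\to\cE'\to\cE\to\bC_p\otimes\lambda\to0$, where $\cE\in\cM_n$, $p\in T$ and $\lambda$ is a line. Over $\cM_n\times T$ it is the bundle of lines $\lambda^{-1}$ in $R\Hom(\cE,\bC_p)=\cE_p^\vee$. Over $\cM_{n+1}\times T$ it is the bundle of lines $\lambda$ in $R\Hom(\bC_p,\cE')[1]=(\cE'\otimes K_S^{-1})_p[-1]$. Here fibres are derived. By (\ref{segre}) the two pushforwards of $(c_1(\lambda)-c_1(\Lambda)/r)^j$ are
$$
\Res\bigl(x^j/\bw(x)\bigr)\quad\mbox{and}\quad-\sigma\Res\bigl(x^j\bw(x+K_S)\bigr).
$$
The two pullbacks of $z$ to $Z$ agree, since $\cE'=\cE$ outside $T$. Multiply by $z$ and by a class on $T$, integrate, and sum over $n$.
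\end{proof}

In particular, with $w^*:=\sigma/w$, we may substitute
\begin{equation}\label{curve}
w+w^*=P
\end{equation}
in all integrals. This expresses each $\mu_j(\pt)$ by those with $j\le r$, and it gives $\mu_{2r}(\pt)=-\sigma$.

Next we recall the construction of the invariants in \cite{Kr} and \cite[Sect.\ 2]{DX}. Let $X$ be a closed oriented Riemannian 4-manifold, and let $c\in H^2(X;\bZ)$ take a value prime to $r$ on some surface. An \emph{instanton of charge} $n$ is a unitary connection with fixed determinant and anti-self-dual trace free curvature on the bundle with invariants $(r,c,n)$. The expected real dimension of the moduli space grows by $4r$ with $n$. An \emph{ideal} instanton consists of an instanton of charge $n-l$ and $l$ points of $X$, the bubbles. We call the metric \emph{good} if there are no reducible instantons up to the charge under consideration. Then the moduli spaces become regular after an arbitrarily small holonomy perturbation, and Uhlenbeck compactness holds for convergent sequences of perturbations.

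For a monomial $z=\prod\mu_{j_i}(\gamma_i)$ one represents the $\gamma_i$ by submanifolds in general position, adds loops generating $\pi_1(X)$ to each of them, and takes small compact neighbourhoods $\nu_i$. A point lies in at most two $\nu_i$, and if in two, then both belong to surfaces. The $i$-th factor of $z$ is represented by a closed rational cycle $V_i$ of finite codimension in the space of irreducible connections on $\nu_i$. The $V_i$ can be taken transverse to countably many given maps from manifolds. Call an ideal instanton \emph{incident} if its restriction to $\nu_i$ lies in $V_i$ whenever $\nu_i$ contains no bubble. Note that
\begin{equation}\label{count}
\mbox{$l$ bubbles remove conditions of real codimension at most $(4r-4)l$.}
\end{equation}
If $\deg z$ is the expected dimension, then for generic data there are finitely many incident instantons, all without bubbles, and $q_{X,c}(z)$ is their signed number. It is independent of the choices and constant along paths of good metrics. For $b^+\ge2$ it is independent of the metric. On a K\"ahler surface the standard orientations differ from the complex ones by a sign independent of $n$.

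\begin{lem}\label{special}
Fix a good metric, a small perturbation (possibly zero) and representatives $V_i$. For $\mu_2$ of a surface we allow the zero set of any section of the determinant line bundle. Assume that all incident ideal instantons are regular and have no bubbles. Then $q_{X,c}(z)$ is the intersection number of the $V_i$ in the regular part of the moduli space.
\end{lem}

\begin{proof}
Incidence is a closed condition, so the incident set is compact. Choose a relatively compact neighbourhood of it in the regular part, and approximate the given data by generic ones. By the implicit function theorem the neighbourhood deforms along with the data. By Uhlenbeck compactness it eventually contains all incident instantons. The intersection number is invariant under this deformation.
\end{proof}

Finally we need the following results of Daemi and Xie \cite[Sect.\ 3]{DX}.

\begin{thm}\label{floer}
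The module $\bV$ has an automorphism $\varepsilon$ of finite order, and a non-degenerate pairing for which $\varepsilon$ and $\bA(\Sigma)$ are graded self-adjoint. A compact oriented 4-manifold $X_1$ with boundary $S^1\times\Sigma$, with an extension of the determinant line bundle, has a relative invariant $[X_1]\in\bV$. Moreover:

(a) If $X=X_1\cup X_2$ is glued along $S^1\times\Sigma$ with a long neck, then for compatible orientations $(\varepsilon^iz[X_1],[X_2])=q_{X,c+i\Sigma}(z)$ for all $z\in\bA(\Sigma)$.

(b) $\bV$ is generated over $\bA(\Sigma)[\varepsilon]$ by $\mathbf 1:=[D^2\times\Sigma]$.
\end{thm}

\section{Framed and coframed sheaves on a curve}

Let $i:C\to S$ be a smooth connected curve of genus $g\ge0$ with $H\cdot C=0$, and put $d:=\Lambda\cdot C$. Fix $o\in C$ and use it to identify each $\Pic^\ell C$ with $J:=\Pic^0C$. Let $\cP_\ell$ be the Poincar\'e bundle of degree $\ell$ that is trivial on $o\times J$. We put
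$$
\bPsi_\ell(x):=1/e_x\bigl(R\Hom_C(\bE|_C,\cP_\ell)\bigr),\qquad k_\ell:=d+(r-1)C^2-r(\ell+g-1)-1.
$$
The series $\bPsi_\ell$ is monic of degree $d-r(\ell+1-g)$. By Grothendieck--Riemann--Roch,
\begin{equation}\label{grr}
-\frac{\bPsi_\ell'}{\bPsi_\ell}=(1-g)\frac{w'}{w}+\int_C\log\bw\bigl(x+c_1(\cP_\ell)-c_1(\Lambda)/r\bigr).
\end{equation}
Thus its coefficients can be regarded as elements of $\bD(C)\otimes H^*(J)$, and $\bPsi_\ell=\bPsi_0w^{-\ell}$. Let $\Psi$ be the $H^0(J)$-component of $\bPsi_0$.

\begin{pro}\label{hecke}
Let $z\in\bD(S\setminus C)$.

(a) For $0\le j<k_\ell$ we have, in $H^*(J)[[t]]$,
$$
\bigl\la z\,\Res\bigl(x^je^{t(\mu_2(C)+C^2x)}\bPsi_\ell\bigr)\bigr\ra_\Lambda=0.
$$

(b) If $g=d=1$ and $C^2=0$, then $\la z\Res\Psi\ra_\Lambda=\la z\ra_{\Lambda(-C)}$.
\end{pro}

\begin{proof}
Let $\cC$ be the stack of coherent sheaves $\cV$ of rank $r$ on $C$. Let $\cF^+$, resp.\ $\cF^-$, be the stack of surjections $\cV\to\cG$, resp.\ injections $\cG\to\cV$, where $\cG$ is a coherent sheaf of rank 1 and degree $\ell$. These stacks are smooth. The maps
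$$
p^\pm=(\cV,\det\cG):\cF^\pm\to\cC\times J
$$
are projective, of relative dimensions $\chi(\cV,\cG)-1$ and $\chi(\cG,\cV)-1$. Put $\xi:=c_1((\det\cG)|_o)$. We claim that
\begin{equation}\label{push}
p^+_*(\xi^j)=\Res\bigl(x^j/e_x(R\Hom_C(\cV,\cP_\ell))\bigr).
\end{equation}
The canonical map $\cG\to\det\cG$ defines a proper morphism from $\cF^+$ to the stack $\bP(R\Hom_C(\cV,\cP_\ell))$ of framed sheaves $\varphi:\cV\to L$, with $\varphi\ne0$ and $L$ a line bundle of degree $\ell$. It identifies the dense open set where $\cG$ is locally free with the set where $\varphi$ is surjective. The set where $\varphi$ has cokernel of length $k$ is parametrized by a divisor of degree $k$ and a surjection onto a line bundle of degree $\ell-k$. Its dimension is therefore smaller by $(r-1)k$. Hence the target has the expected dimension and the morphism is birational. Now (\ref{push}) follows from (\ref{segre}).

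Let $Z$ be the derived stack of exact sequences
$$
0\to\cE'\to\cE\to i_*\cG\to0
$$
with $\cE\in\cM_n$ and $\cG$ as before. We have canonically $\det\cE'=\Lambda(-C)$. As $H\cdot C=0$, the sheaf $\cE'$ is stable if and only if $\cE$ is. So $\cE'$ lies in a moduli stack $\cM'$ for the determinant $\Lambda(-C)$. With $N:=\cO_C(C)$, adjunction gives
$$
R\Hom(\cE,i_*\cG)=R\Hom(i^*\cE,\cG),\qquad R\Hom(i_*\cG,\cE'[1])=R\Hom(\cG,i^*\cE'\otimes N).
$$
An extension $\cE$ is torsion free precisely when the corresponding map $\cG\to i^*\cE'\otimes N$ is injective. Therefore $Z$ is a derived fibre product in two ways,
$$
\cM_n\times_\cC\cF^+\cong Z\cong\cM'\times_\cC\cF^-,
$$
the maps to $\cC$ being $\cE\mapsto i^*\cE$ and $\cE'\mapsto i^*\cE'\otimes N$.

On $Z$ the class $z$ is the same for $\cE$ and $\cE'$. Since $\mu_2(C)=-\mathrm{ch}_2/[C]$, the class $\mu_2(C)+C^2\xi$ for $\cE$ equals $\mu_2(C)$ for $\cE'$. For $\alpha\in H^*(J)$ consider
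$$
\int_{[Z]^\vir}\alpha\,z\,\xi^je^{t(\mu_2(C)+C^2\xi)}.
$$
Pushing forward to $\cM_n\times J$, using (\ref{push}) and summing over $n$, we get the expression in (a) paired with $\alpha$. Pushing forward to $\cM'\times J$ we get the integral of $\alpha ze^{t\mu_2(C)}p^-_*(\xi^j)$. The sheaf $i^*\cE'\otimes N$ has degree $d+(r-1)C^2$, so $p^-$ has relative dimension $k_\ell$. Thus $p^-_*(\xi^j)$ has negative degree for $j<k_\ell$, and (a) follows.

For (b) take $\ell=j=t=0$ and let $\alpha$ be the point class. A stable bundle $\cV$ of degree 1 on an elliptic curve has $\Hom(L,\cV)=\bC$ for all $L\in J$. So $p^-$ is birational and $p^-_*1=1$.
\end{proof}

We fix some notation for the curve (\ref{curve}) with $P=P_0$. It is parametrized by $x=y-y^{-1}$, $w=y^r$, and the involution $w\mapsto w^*$ becomes $y\mapsto y^*:=-1/y$. It has $r-1$ nodes. Their preimages are the pairs $y_j,y_j^*$, where
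$$
y_j:=-\sqrt{-1}\,e^{\pi\sqrt{-1}\,j/r},\qquad y_j-y_j^*=2\sin(\pi j/r)\qquad(0<j<r).
$$
Their $x$-coordinates $x_j$ are distinct, and
$$
\kappa:=\cot(\pi/2r)=\sum\sin(\pi j/r)=-\sum y_j^*.
$$

We first apply Proposition \ref{hecke} to an exceptional curve. Blow-up formulas of this kind are known from \cite{FS}, \cite{NY}, \cite{KT}. The solution in the proof of (b) is a Baker--Akhiezer function in the sense of Krichever.

\begin{pro}\label{blow}
There is a series $B\in\bA(\pt)[[t]]$, depending only on $r$, such that
$$
\la z\,e^{t\mu_2(E)}\ra=\la z\,B(t)\ra
$$
for every $(-1)$-curve $E$ with $H\cdot E=\Lambda\cdot E=0$ and every $z\in\bD(S\setminus E)$. Moreover:

(a) $B(t)=1-\binom{2r-2}{r-1}t^{2r}/(2r)!+O(t^{2r+1})$.

(b) For $P=P_0$ the series $B'/B$ defines a meromorphic function on $\bC$, and $t+B'(t)/B(t)\to-\kappa$ as $t\to-\infty$.
\end{pro}

\begin{proof}
Here $k_\ell=-r\ell$ and $\bPsi_{-1}=1+\mu_2(E)/x+\cdots$. We compute in the $\bA(\pt)$-module obtained from $\bD(S)$ by dividing out the elements orthogonal to $\bD(S\setminus E)$; in it (\ref{curve}) holds. With $\tau:=e^{t\mu_2(E)}$, the series $\varphi=\tau\bPsi_{-1}=\tau+(d\tau/dt)/x+\cdots$ satisfies
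\begin{equation}\label{system}
\Res(e^{-tx}x^jw^k\varphi)=0\qquad(0\le j<r,\ k\ge0).
\end{equation}
The $x^jw^k$ are monic of degrees $0,1,2,\dots$. So for $t=0$ this is a unitriangular system for the coefficients of $x^{-1},x^{-2},\dots$ in $\varphi$. Hence, order by order in $t$, there is exactly one solution with any given constant term. Let $1+\rho(t)/x+\cdots$ be the solution over $\bA(\pt)[[t]]$. Then $d\tau/dt=\rho\tau$, and we put $B:=\exp\int_0^t\rho$.

(a) Regard $\sigma$ in (\ref{curve}) as an indeterminate, and give $x,t,\mu_j(\pt),\sigma$ the weights $1,-1,j,2r$. Then $\rho$ has weight 1. For $\sigma=0$ we have $w=P$ and $\varphi=1$. Therefore $\rho=a\sigma t^{2r-1}+O(t^{2r})$ with $a\in\bC$. To find $a$, put $P=x^r$ and work modulo $\sigma^2$, so that $w^k=x^{rk}-k\sigma x^{r(k-2)}$ and $\varphi=1+\sigma\varphi_1$. By (\ref{system}), $\Res(x^ne^{-tx}\varphi_1)$ equals $(-t)^{2r-1-n}/(2r-1-n)!$ for $r\le n<2r$, and vanishes for the other $n\ge0$. Multiplying by $t^n/n!$ and summing we get
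$$
(2r-1)!\,a=\sum_{k=0}^{r-1}(-1)^k\binom{2r-1}{k}=(-1)^{r-1}\binom{2r-2}{r-1}.
$$

(b) Consider the forms
$$
\eta=\frac{y^{r-1}f(y)\,dy}{\prod_j(y-y_j)(y-y_j^*)},\qquad f\in\bC[y],\quad\deg f\le r-1,
$$
subject to the $r-1$ linear conditions
\begin{equation}\label{match}
e^{-ty_j}\res_{y_j}\eta+e^{-ty_j^*}\res_{y_j^*}\eta=0.
\end{equation}
The expansion of $\varphi=e^{-t/y}\eta/dx$ at $y=\infty$ solves (\ref{system}). Indeed, $e^{-tx}x^jw^k\varphi\,dx=e^{-ty}x^jy^{rk}\eta$ is regular at $y=0$ for $j<r$, and its finite residues cancel in pairs. If $t=0$ and $\deg f<r-1$, then $\varphi$ has constant term zero and so vanishes. Hence (\ref{match}) has a unique solution $f$ that is monic of degree $r-1$. It is meromorphic in $t$ and regular at $t=0$, and $t+\rho(t)$ is the coefficient of $dy/y$ in $\eta$ at infinity. For $t\to-\infty$ the conditions tend, after scaling, to the non-singular system $f(y_j)=0$. Thus $\eta\to y^{r-1}dy/\prod(y-y_j^*)$ and $t+\rho\to\sum y_j^*$.
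\end{proof}

Now let $C=F$ be a smooth fibre of a fibration, and $H=F$. Cycles in $F$ can be moved to a nearby fibre, so $\bD(F)$ maps to $\bD(S\setminus F)$. Let $I$ be the ideal of all $R\in\bD(S\setminus F)$ such that $\la Rz\ra_{\Lambda(iF)}=0$ for all $z\in\bD(S\setminus F)$ and $i\in\bZ$. Put $D:=w-w^*$ and
$$
Q:=\sum_{j=2}^r(-1)^j\mu_j(F)x^{r-j},\qquad R_\gamma:=\sum_{j=2}^r(-1)^j\mu_j(\gamma)x^{r-j}\quad(\gamma\in H_1(F)).
$$

\begin{pro}\label{fibre}
Let $A$ be a $\bZ/2$-graded quotient of $\bD(S\setminus F)/I$ in which the product of any two odd elements vanishes. Then the following holds in $A((1/x))$.

(a) $D^2=P^2-4\sigma$, $\ w'/w=P'/D$, and
$$
\frac{\Psi'}{\Psi}=(g-1)\frac{D'}{D}+\frac{T}{D},\qquad\mbox{where }\ T:=\frac drP'-Q.
$$

(b) There is an $A[x]$-linear involution $*$ of the ring $A[x,D,D^{-1}]$ with $D^*=-D$. It commutes with $d/dx$.

(c) If $\Xi$ is one of the series $\Psi$, $\Psi R_\gamma/D$, $\Psi P'/D$, and $g\ge1$, then
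$$
D\,\Xi\in A[x,D],\qquad\Xi+\Xi^*\in A[x],\qquad\Xi^*=O(x^{-k_0-1}).
$$
\end{pro}

\begin{proof}
(a) The first two formulas follow from (\ref{curve}). Write $\bw|_F=w\exp(\psi+\phi[o])$, where $\psi$ is the component in $H^1(F)$. By Lemma \ref{point}, applied to $F$, the series $D\psi$ and $D\phi+(2g-2)w'$ are polynomials. Taking polynomial parts we find
$$
D\cdot(\psi/\gamma)=R_\gamma,\qquad D\phi+(g-1)(D'-P')=Q.
$$
By (\ref{grr}) we have $-\Psi'/\Psi=\phi+(1-g-d/r)w'/w$, and (a) follows. Formula (\ref{grr}) also shows that the K\"unneth components of $\bPsi_0$ along $H^1(J)$ are the $\pm\Psi R_\gamma/D$, and that its part in $H^2(J)$ is $\Psi P'/D$ times the theta class.

(b) Both $w^k$ and $w^{*k}$ satisfy the recursion
\begin{equation}\label{rec}
u_{k+1}+\sigma u_{k-1}=Pu_k.
\end{equation}
If $b$ and $bD$ are polynomials, then so is $bw^*$, and hence so is $bw^{*k}$ for all $k$. This forces $b=0$. Thus $1,D$ is a basis of $A[x,D]$ over $A[x]$, which gives (b).

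(c) Let $u_k$ be the part of $\Xi w^k$ with negative powers of $x$. Proposition \ref{hecke}(a) with $t=0$ and $\ell=-k$ says that $u_k=O(x^{-k_0-1-rk})$. So for large $k$ the series $Pu_k$ has no polynomial part, and (\ref{rec}) holds. Then
$$
u_{k+1}-w^*u_k=w^{-n}(u_{k+n+1}-w^*u_{k+n})
$$
for all $n\ge0$, and the left hand side must vanish. Hence $u_k=uw^{*k}$ for large $k$, with $u=O(x^{-k_0-1})$. The series $a_k:=\Xi w^k-uw^{*k}$ are polynomials for large $k$, and by (\ref{rec}) for all $k$. Now $D\Xi=a_1-w^*a_0$ and $Du=a_1-wa_0$. Therefore $\Xi^*=-u$ and $\Xi+\Xi^*=a_0$.
\end{proof}

Recall from \cite{OG2}, \cite{Yo} that on a K3 surface, for $v(n)=2m\ge0$, the space $M_n$ is non-empty and smooth of dimension $2m$, and
\begin{equation}\label{fujiki}
\int_{M_n}\mu_2(h)^{2m}=\frac{(2m)!}{2^mm!}(h^2)^m\qquad(h\in H_2(S)).
\end{equation}

\begin{cor}\label{k3}
Let $S$ be an elliptic K3 surface with fibre $F$, let $H=F$, and let $\Lambda$ be the class of a section. There is $u\in\bA(\pt)$ such that
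$$
\la uz\,e^{t\mu_2(h)}\ra_\Lambda=z(P_0)\,e^{t^2h^2/2}
$$
for all $z\in\bA(\pt)$ and all $h\in H_2(S)$ with $h\cdot F=0$. Here $z(P_0)$ is the value of $z$ at $P=P_0$.
\end{cor}

\begin{proof}
Apply Proposition \ref{fibre} to $A=\bD(S\setminus F)/I$, with $g=d=1$ and $k_0=0$. As $\Psi$ is monic of degree one, (c) gives
$$
\Psi+\Psi^*=x+b\quad(b\in A),\qquad(\Psi-\Psi^*)\,w'/w=r.
$$
By (a), $\Psi'/\Psi$ changes sign under $*$. So $v:=-\Psi\Psi^*$ lies in $A$, and $\Res\Psi=-\Res\Psi^*=v$. Differentiating the first equation gives $(\Psi-\Psi^*)\Psi'/\Psi=1$. Therefore $w=\Psi^r$. It follows that $b=0$, $v^r=1$ and
$$
P(\Psi-v/\Psi)=\Psi^r+(-v/\Psi)^r.
$$
Hence $v=\mu_2(\pt)/r$, and $P\equiv P_0$ modulo $v-1$. Put $u:=\sum_{i=0}^{r-1}(\mu_2(\pt)/r)^i$. Then $uz=z(P_0)u$ in $A$. The class $h$ comes from $S\setminus F$, so Proposition \ref{hecke}(b) gives
$$
\la u\,\mu_2(h)^k\ra_\Lambda=\sum_{i=0}^{r-1}\la\mu_2(h)^k\ra_{\Lambda(-iF)}.
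$$
The virtual dimensions for $\Lambda(-iF)$ are even and congruent to a constant minus $2i$ modulo $2r$. So for even $k$ exactly one $i$ contributes, and (\ref{fujiki}) gives the result.
\end{proof}

\section{Proof of Theorem 1.1}

Let $H$ be ample on $S$. Let $\pi:\hat S\to S$ be the blow-up of $m\ge0$ distinct points, with exceptional curves $E_1,\dots,E_m$, and let $S^\circ$ be the complement of these points in $S$. Objects belonging to $(\hat S,\pi^*H,\pi^*\Lambda)$ carry a hat. We identify $\bD(S)$ with $\bD(S^\circ)\subset\bD(\hat S)$. Let $O_n\subset M_n$ be the locus of obstructed sheaves, where $\Ext^2(\cE,\cE)_0\ne0$. By \cite{GL}, \cite{OG1} there is a function $\beta$, bounded below and tending to $\infty$, with $\dim O_n\le v(n)-\beta(n)$.

\begin{lem}\label{dim}
There is a function $\hat\beta$ with the same two properties, independent of $m$, such that $\dim\hat O_n\le v(n)-\hat\beta(n)$. For large $n$ the pullbacks of unobstructed vector bundles on $S$ are dense in $\hat M_n$.
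\end{lem}

\begin{proof}
For $\hat\cE\in\hat M_n$ the bundle $\cE=(\pi_*\hat\cE)^{\vee\vee}$ is stable. By Serre duality and Hartogs' theorem it is obstructed if $\hat\cE$ is. Write $c_2(\cE)=n-l$. We claim that $l\ge0$, with equality only for $\hat\cE=\pi^*\cE$, and that for given $\cE$ the sheaves $\hat\cE$ depend on at most $(2r-\epsilon)l$ parameters, where $\epsilon=r/(1+r^2)$. The lemma follows, with $\hat\beta(n)=\inf_{l\ge0}(\beta(n-l)+\epsilon l)$, because every component of $\hat M_n$ has dimension at least $v(n)$.

The subsheaves of colength $l$ in a bundle depend on $(r+1)l\le(2r-\epsilon)l$ parameters \cite{EL}. So we may assume that $\hat\cE$ is locally free, and treat one exceptional curve $E$ at a time. Suppose that
$$
\hat\cE|_E=\cO(a)^s\oplus\bigoplus_{k=1}^{r-s}\cO(a+b_k),\qquad b_k\ge1,\quad0<s<r,
$$
and let $\cE'$ be the kernel of $\hat\cE\to\cO_E(a)^s$. Then $\cE'|_E$ is an extension of $\bigoplus\cO(a+b_k)$ by $\cO(a+1)^s$, and $\hat\cE$ is recovered from this subsheaf. So, given $\cE'$, it depends on at most $s\sum b_k$ parameters. On the other hand the discriminant $2rc_2-(r-1)c_1^2$ drops by $s\sum(2b_k-1)$.

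We repeat this step. The degree on $E$ increases and the largest summand does not. So we arrive at a bundle with restriction $\cO(a)^r$, which near $E$ is a twist of $\pi^*\cE$. Call $s\sum(b_k-1)$ the saving of a step. A step with positive saving has drop at most $2+r^2$ times its saving. A step without saving is the last one and has drop at most $r^2$. It is not the first one, since $\hat\cE|_E$ has degree 0. Thus the total drop $2rl$ is at most $2+2r^2$ times the total saving, as claimed.
\end{proof}

In particular, for large $n$ the virtual class of $\hat M_n$ is the fundamental class of its reduction. The next lemma can also be extracted from \cite{KT}.

\begin{lem}\label{same}
$\la z\ra_{\hat S}=\la z\ra_S$ for all $z\in\bD(S)$.
\end{lem}

\begin{proof}
By (\ref{curve}) we may multiply $z$ by a power of $-\sigma\mu_{2r}(\pt)$. So we may assume that $z$ has degree $2v(n)$ with $n$ large. By Lemma \ref{dim}, $M_n$ and $\hat M_n$ share a smooth dense open set of vector bundles. Let $\Gamma$ be a resolution of its closure in $M_n\times\hat M_n$, and pull back the two universal sheaves to $\Gamma\times S^\circ$. They have homological dimension at most one and are locally free outside codimension three, so they are reflexive.

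The two sheaves are isomorphic over a dense open subset of $\Gamma$. Twist one of them by a divisor on $\Gamma$ so that, for each prime divisor $\Gamma'\subset\Gamma$, this isomorphism is regular and non-zero at the generic point of $\Gamma'\times S^\circ$. A non-zero map between stable sheaves of equal slope is generically invertible. So we get an isomorphism in codimension one, and hence everywhere. Thus the two pullbacks of $z$ to $\Gamma$ agree.
\end{proof}

Fix $N$, and a K\"ahler metric on $\hat S$ in a class $H-\delta\sum E_i$. We take $\delta>0$ so small that for $c_2\le N$ stability and semistability agree with $H$-stability. This metric is good. The Kobayashi--Hitchin correspondence \cite{LT} identifies the instantons of charge $n\le N$ with the vector bundles in $\hat M_n$, and the regular ones with the unobstructed ones.

For $\cE_t\in\hat M_N$ let $h_t$ be the Hermite--Einstein metric on $\cE_t^{\vee\vee}$. We normalize it, locally in $t$, by fixing the induced metric on $\Lambda$. We need the following form of the continuity theorem (cf.\ \cite{GSTW}).

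\begin{lem}\label{cont}
On the open set where the universal sheaf is locally free, $h_t$ and its derivatives along $\hat S$ depend continuously on $t$.
\end{lem}

\begin{proof}
Let $t_k\to t$. Choose a Hermitian line bundle $L$ and sections $s_1,\dots,s_p$ generating $\bE\otimes L$ near $t\times\hat S$. Let $\lambda_k^2$ be the maximum of $\sum|s_i|^2$ for $h_{t_k}$. By the Bochner formula and the mean value inequality, the $L^2$-norm of $(s_i/\lambda_k)_i$ is bounded away from zero. After passing to a subsequence, the connections converge outside a finite set to that of a polystable bundle $\cE_\infty$ of the same slope. The bounded sections $s_i/\lambda_k$ converge to holomorphic sections, not all zero. These satisfy the relations of the $s_i$ in $\cE_t$. So they define a non-zero map $\cE_t^{\vee\vee}\to\cE_\infty$, which is an isomorphism by stability.

Thus some $|s_{i_1}\wedge\dots\wedge s_{i_r}|/\lambda_k^r$ has a non-zero limit at some point. As the metric on $\Lambda$ is fixed, $\lambda_k$ is bounded. Hence, where $\cE_t$ is locally free, $h_{t_k}$ is locally bounded above, and then also below. By the interior estimates for the Hermite--Einstein equation \cite{BS} a subsequence converges smoothly there. The limit is a multiple of the metric of $\cE_\infty$, so it is $h_t$.
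\end{proof}

\begin{pro}\label{large}
There is $N_0$, independent of $m$, such that $q_{\hat S}(z)=\la z\ra_{\hat S}$ for all $N\ge N_0$ and all $z\in\bA(\hat S)$ of degree $2v(N)$.
\end{pro}

\begin{proof}
By Lemma \ref{dim} we can choose $N_0$ so that
$$
\dim\hat O_N<v(N),\qquad\dim\hat M_{N-l}<v(N-l)+2l=v(N)-(2r-2)l\quad(l\ge1).
$$
Let $z=\prod z_i$ be a monomial. Take the zero perturbation, and take the $V_i$ transverse to stratifications of the spaces of instantons that are compatible with the obstructed loci. By (\ref{count}) all incident ideal instantons are regular and have no bubbles. By Lemma \ref{special} their signed number is $q_{\hat S}(z)$.

Let $U_i\subset\hat M_N$ be the open set of sheaves that are locally free on $\nu_i$. By Lemma \ref{cont}, restriction of the connection is a continuous map $f_i$ on $U_i$, compatible with the universal projective bundles. So $z_i|_{U_i}$ is the image of the pullback of the dual class of $V_i$. By the Mayer--Vietoris sequence, $z_i$ lifts to a class with support in $Z_i:=(\hat M_N\setminus U_i)\cup f_i^{-1}(V_i)$ that extends this pullback. A sheaf in $\bigcap Z_i$ gives an incident ideal instanton, with bubbles at its singular points. So $\bigcap Z_i$ is the finite set found above, and the local contributions to $\int_{\hat M_N}z$ are the same as before.
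\end{proof}

The last ingredient is one coefficient of the gauge theoretical blow-up formula of Culler \cite{Cu}. We give the argument because we need it also for $b^+=1$.

\begin{pro}\label{glue}
There is a constant $\gamma_r$ with the following property. Let $z\in\bA(S)$ have degree $2v(n)$, and put $\hat z:=z\prod_{i=1}^m\mu_2(E_i)^{2r}$. Then $q_{\hat S}(\hat z)=\gamma_r^m\,q_S(z)$ for suitable K\"ahler metrics on $\hat S$ with arbitrarily small $\delta$.
\end{pro}

\begin{proof}
Consider the convex set of metrics on $\hat S$ that agree with the K\"ahler metric of $S$ outside given small balls around the $m$ points. It contains K\"ahler metrics with small $\delta$, and also connected sum metrics on $S\#m\overline{\bC\bP}{}^2$ with small necks. We claim that all its members are good if the balls are small enough. A reducible instanton with a summand of rank $r'$ and first Chern class $c'$ gives an anti-self-dual closed form in the class $\zeta=rc'-r'\Lambda$. Its $L^2$-norm is bounded in terms of the charge. The class $H$ has a representative that vanishes on the balls and is $L^2$-close to the K\"ahler form, so that its anti-self-dual part is small. Hence $|\zeta\cdot H|<1$. But $\zeta\cdot H$ is an integer not divisible by $r$. This proves the claim, and we may compute with small necks.

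On $S$ choose generic data for $z$, supported outside the balls; this is possible by unique continuation. In each $\overline{\bC\bP}{}^2$, with the Fubini--Study metric, take $2r$ general lines. The bundle has degree zero on them. So the coupled Dirac operator on a line has index zero, and its determinant line bundle, whose first Chern class is $\mu_2(E_i)$, has a canonical section. This section does not vanish at the trivial connection. We use the zero sets as representatives.

Let the necks shrink, and consider a limit of incident ideal instantons of charge $n+m$. Each $\overline{\bC\bP}{}^2$ carries charge at least one. By (\ref{count}), $S$ carries charge at least $n$. So equality holds everywhere, and on $S$ the limit is one of the finitely many regular instantons counted by $q_S(z)$. A bubble on $\overline{\bC\bP}{}^2$ would leave the trivial connection and meet at most two of the lines, so there is none. Thus on $\overline{\bC\bP}{}^2$ the limit lies in the common zero set of the $2r$ sections in the moduli space of based $SU(r)$-instantons of charge one. For the same reason this zero set is compact.

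That moduli space is regular of dimension $4r$, since the metric is anti-self-dual with positive scalar curvature. Let $\gamma_r$ be the Euler number of the sum of the $2r$ line bundles on it, relative to the sections. By the gluing theorem \cite[7.2]{DK}, near the incident set the moduli space of $\hat S$ is regular, and it is modelled on the product of the moduli space of $S$ with $m$ copies of the based moduli space. The restriction maps converge as the necks shrink, and the orientations correspond by excision. Now apply Lemma \ref{special}.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We may assume that $z$ has degree $2v(n)$. Then $\hat z$ has degree $2v(n+m)$. Put $\gamma:=-\binom{2r-2}{r-1}$. For all large $m$, Propositions \ref{glue}, \ref{large}, \ref{blow}(a) and Lemma \ref{same} give
$$
\gamma_r^m\,q_S(z)=q_{\hat S}(\hat z)=\la\hat z\ra_{\hat S}=\gamma^m\la z\ra_{\hat S}=\gamma^m\la z\ra_S.
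$$
By (\ref{fujiki}) there is an example with $\la z\ra_S\ne0$. Comparing $m$ and $m+1$ for this example shows that $\gamma_r=\gamma$. As $\gamma\ne0$, the theorem follows.
\end{proof}

\section{Proof of Theorem 1.2}

Let $S=\Sigma\times\bP^1$ with fibre $F=\Sigma$, so that $\bD(S\setminus F)=\bD(\Sigma)$. Let $\Lambda$ be the pullback of a line bundle of degree $d$ on $\Sigma$. By Lemma \ref{point}, each $\mu_j(\gamma)$ with $j>r$ is congruent modulo $I$ to a polynomial in those with smaller $j$. So $\bA(\Sigma)\to\bD(\Sigma)/I$ is surjective.

A product metric with a long neck in $\bP^1$ is K\"ahler, and for bounded $c_2$ the corresponding stability is $F$-stability. We may take its class to be integral, with $\Lambda$ of degree prime to $r$. By Theorems \ref{A} and \ref{floer}, the ideal $I\cap\bA(\Sigma)$ annihilates $\bV$. Hence the image $A$ of $\bA(\Sigma)$ in $\End\bV$ is a quotient of $\bD(\Sigma)/I$. It is finite dimensional, and it is generated by the coefficients of $P$, $Q$ and the $R_\gamma$.

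Consider a character $A\to\bC$ with $P=P_0$. The form $Q\,dx/D$ on the $y$-sphere has at most simple poles, at the $y_j$ and $y_j^*$, and it changes sign under $y\mapsto y^*$. So
\begin{equation}\label{mj}
\frac{Q\,dx}{D}=\sum_{j=1}^{r-1}m_j\Bigl(\frac{dy}{y-y_j}-\frac{dy}{y-y_j^*}\Bigr)
\end{equation}
with $m_j\in\bC$, and these numbers determine the character. Expanding at infinity we get $\mu_2(\Sigma)=2\sum m_j\sin(\pi j/r)$.

\begin{lem}\label{bound}
The $m_j$ are integers with $|m_j|\le g-1$.
\end{lem}

\begin{proof}
By Proposition \ref{fibre}(c), $\Theta:=D\Psi$ lies in $\bC[x,D]$. So it is a Laurent polynomial in $y$ with $\Theta(y_j)=\Theta(y_j^*)$. By Proposition \ref{fibre}(a) and (\ref{mj}) its orders at $y_j$ and $y_j^*$ are $g-m_j$ and $g+m_j$. These are non-negative integers. If one of them were zero, then both would be, which is impossible.
\end{proof}

\begin{lem}\label{simple}
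If $A$ has a character with $P=P_0$ and all $m_j=g-1$, then the corresponding local factor of $A$ is $\bC$.
\end{lem}

\begin{proof}
Otherwise the character lifts to a surjection $A\to\bC[\epsilon]/(\epsilon^2)$, with $\epsilon$ odd or even. We write $f=f_0+\epsilon f_1$ for the images of our series. The function $\Psi_0$ has order $0$ at $y_j$ and order $2g-2>0$ at $y_j^*$.

Let $\epsilon$ be odd. By Proposition \ref{fibre}(c), $\Psi_0R_{\gamma,1}$ lies in $\bC[x,D]$ and so has equal values at $y_j$ and $y_j^*$. Hence $R_{\gamma,1}(x_j)=0$ for all $j$. As $\deg R_{\gamma,1}\le r-2$, it vanishes. This contradicts surjectivity.

Let $\epsilon$ be even. Put $\Delta:=D^2=P^2-4\sigma$, and write $\Theta=a+bD$ with polynomials $a,b$. The $*$-invariant part of the equation $\Theta'=\Theta\cdot(gD'/D+T/D)$ reads
\begin{equation}\label{ode}
2\Delta\,(a'-bT)=g\,\Delta'a.
\end{equation}
At $x_j$ the polynomial $\Delta_0$ has a double zero, and $2a_0=\Theta_0+\Theta_0^*$ has a simple zero. So (\ref{ode}) modulo $\epsilon$ gives $(a_0'-b_0T_0)(x_j)=g\,a_0'(x_j)\ne0$. The coefficient of $\epsilon$ in (\ref{ode}), evaluated at $x_j$, now gives $\Delta_1(x_j)=0$. Since $\Delta_1=2P_0P_1$, $P_0(x_j)\ne0$ and $\deg P_1\le r-2$, we get $P_1=0$. Then $d(\Theta_1/\Theta_0)=-Q_1dx/D$. The differential of a rational function has no residues, so $Q_1(x_j)=0$ for all $j$, and $Q_1=0$. This is again a contradiction.
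\end{proof}

It remains to show that this character occurs. Take a K3 surface whose Picard group is generated by an ample class $h$ with $h^2=2g-2$. Blow up the base points of a Lefschetz pencil in $|h|$. We obtain a Lefschetz fibration $X_0\to S^2$ with fibre $\Sigma$ in the class $h-\sum E_i$. All fibres are irreducible, and the Euler number shows that some are singular. Let $X_0^\circ$ be the complement of a neighbourhood of a smooth fibre.

\begin{lem}\label{model}
The character in Lemma \ref{simple} exists. If $e\in A$ is its idempotent, then $e[X_0^\circ]\ne0$ for a suitable class $c_0\in H^2(X_0;\bZ)$ with $c_0\cdot\Sigma=d$.
\end{lem}

\begin{proof}
The diffeomorphisms of a K3 surface act transitively on the primitive classes of given square \cite{Mat}. So we may identify our K3 surface smoothly with an elliptic one with fibre $f$ and section $s$, in such a way that $h=df+h'$, where $h'$ is primitive and orthogonal to $f$ and $s$. Let $c_0$ be the pullback of $s$. We compute the invariants of $X_0$ in this complex structure. By Theorem \ref{A}, Proposition \ref{blow}, Lemma \ref{same} and Corollary \ref{k3}, for $z\in\bA(\pt)$,
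$$
q_{X_0,c_0}\bigl(uz\,e^{t\mu_2(\Sigma)}\bigr)=\pm z(P_0)\,G(t),\qquad G(t):=\bigl(e^{t^2/2}B(-t)\bigr)^{2g-2},
$$
where $B$ is taken at $P=P_0$. Choose $z$ with $z(P_0)=1$ that acts on $\bV$ as the projection onto $\bV_0$. Then
$$
G(t)=\pm\bigl(uz\,e^{t\mu_2(\Sigma)}[X_0^\circ],\mathbf 1\bigr)=\sum_\lambda p_\lambda(t)e^{\lambda t}
$$
with polynomials $p_\lambda$, where $\lambda$ runs through the eigenvalues of $\mu_2(\Sigma)$ on $\bV_0$. These are real by Lemma \ref{bound}. So for $t\to+\infty$ the quotient $G'/G$ tends to the largest $\lambda$ with $p_\lambda\ne0$. By Proposition \ref{blow}(b) the limit is $(2g-2)\kappa$. By Lemma \ref{bound} this value arises only when all $m_j=g-1$.
\end{proof}

Lemmas \ref{bound}, \ref{simple} and \ref{model} together prove Theorem \ref{B}.

\section{Proof of Theorems 1.3 and 1.4}

We use the following result of Donaldson \cite{Do2} and Smith \cite{Sm}. Let $(X,\omega)$ be a closed symplectic 4-manifold with $[\omega]$ integral. Then for all large even $k$ there is a Lefschetz pencil on $X$ with irreducible fibres dual to $k[\omega]$. Blowing up its base points gives a Lefschetz fibration with sections and non-separating vanishing cycles, whose genus is at least two for large $k$. Every symplectic form can be perturbed and rescaled to an integral one. So the last statement of Theorem \ref{C} follows from the first.

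\begin{proof}[Proof of Theorem 1.3]
Put $\Sigma:=F$ and $d:=c\cdot F$. The idempotent $e$ is a polynomial in the even generators of $\bA(\Sigma)$. As $\varepsilon$ has finite order, there is a projection $e'$ onto one of its eigenspaces with $e'e[X_0^\circ]\ne0$. Write $\Pi:=e'e=\sum\varepsilon^iz_i$, where the $z_i$ are polynomials in the $\mu_j(\pt)$ and $\mu_j(\Sigma)$. By Theorems \ref{B}(b) and \ref{floer}(b), the image of $\Pi$ is the line spanned by $\Pi\mathbf 1$. The pairing is non-degenerate on this line.

For a Lefschetz fibration $Z\to S^2$ with fibre $\Sigma$ and $b^+\ge2$, equipped with a line bundle $c_Z$ of fibre degree $d$, put
$$
\tau(Z):=\sum_iq_{Z,c_Z+i\Sigma}(z_i).
$$
Suppose that $Z=Z_1\cup Z_2$ is cut along the preimage of a circle over which the fibration, together with the line bundle, is a product. Then $\tau(Z)=\pm(\Pi[Z_1],\Pi[Z_2])$, and so
\begin{equation}\label{cut}
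\tau(Z)\ne0\quad\Longleftrightarrow\quad\Pi[Z_1]\ne0\ \mbox{ and }\ \Pi[Z_2]\ne0.
\end{equation}
In particular $\tau(Z)\ne0$ if and only if $\Pi[Z^\circ]\ne0$, where $Z^\circ$ is the complement of a neighbourhood of a smooth fibre. Hence $\tau(X_0)\ne0$. By induction $\tau$ is non-zero on every fibre sum of copies of $(X_0,c_0)$, however the fibres and line bundles are identified.

Now $X^\circ$ is a boundary sum, along fibres, of Lefschetz fibrations $W_1,\dots,W_n$ over discs with one critical point each. All non-separating simple closed curves on $\Sigma$ are equivalent under diffeomorphisms. Moreover a line bundle on $W_k$ is determined by its fibre degree, since $H^2(W_k;\bZ)=\bZ$. So each $(W_k,c)$ embeds in a copy of $(X_0,c_0)$ as a neighbourhood of a singular fibre. Form the fibre sum $Z$ of these $n$ copies at the fibres in the $\partial W_k$ along which the boundary sum was taken, using the same identifications. Then $Z$ contains $(X^\circ,c)$ as the preimage of a disc. Since $\tau(Z)\ne0$, (\ref{cut}) gives $\Pi[X^\circ]\ne0$. Thus $\tau(X)\ne0$.
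\end{proof}

\begin{proof}[Proof of Theorem 1.4]
The condition is necessary because $S^2$ is simply connected. For the converse we may assume that $Y$ is connected. Recall that for a compact connected Lie group $K$ the $K$-bundles on $Y$ are classified by
$$
H^2(Y;\pi_1K)=H_1(Y;\bZ)\otimes\pi_1K.
$$
Our bundle is therefore a connected sum of bundles on the prime summands of $Y$, and it is trivial on the summands $S^1\times S^2$. Flat connections on the summands can be glued. So it suffices to show that on an irreducible $Y$ every $G$-bundle is flat.

If $K\subset G$ is connected of maximal rank, then $\pi_1K\to\pi_1G$ is onto, so every $G$-bundle reduces to $K$. If $b_1(Y)=0$, take a maximal torus for $K$; all line bundles on $Y$ are flat, and we are done. If $b_1(Y)>0$, take $K$ semisimple with all simple factors of type $A$, which is possible by \cite{BdS}. A $K$-bundle is flat if and only if the associated bundle for the adjoint group is. So we may assume that $G=PU(r)$. Our bundle then comes from a unitary bundle, with first Chern class $c_Y$, say.

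By \cite[Thm.\ 2, Prop.\ 15]{KM1}, $Y$ embeds as a separating hypersurface in a closed symplectic 4-manifold $(X,\omega)$ with $b^+\ge2$ for which $H^2(X;\bZ)\to H^2(Y;\bZ)$ is onto. Make $[\omega]$ integral and take a pencil as above with $k$ divisible by $r$. We may assume that $Y$ misses the base points. Let $\hat X$ be the resulting Lefschetz fibration, with fibre $F$. Extend $c_Y$ to $X$ and add a multiple of an exceptional section, so as to get a class $c$ on $\hat X$ with $c\cdot F=1$. By Theorem \ref{C}, $q_{\hat X,c+iF}\ne0$ for some $i$. The class $c+iF$ restricts to $c_Y$ modulo $r$.

Hence for every metric on $\hat X$ there is an instanton with this first Chern class and with charge below a fixed bound. Indeed, otherwise the metric would be good and the invariant would vanish by Lemma \ref{special}. Insert cylinders $[-L,L]\times Y$ with $L\to\infty$. On suitable segments of length one the energy tends to zero. By Uhlenbeck's theorem the connections on these segments subconverge to a flat connection on the given $PU(r)$-bundle.
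\end{proof}

\begin{cor}
Let $K\subset S^3$ be a non-trivial knot and $\zeta$ a primitive $r$-th root of unity. There is an irreducible representation $\pi_1(S^3\setminus K)\to SU(r)$ that maps the longitude to $\zeta\cdot\mathrm{id}$.
\end{cor}

\begin{proof}
The zero surgery on $K$ is irreducible \cite{Ga}, so each of its $r$ principal $PU(r)$-bundles is flat. Over the knot complement the holonomy lifts to $SU(r)$, and the image of the longitude is the central element that classifies the bundle. Choose the bundle for which it is $\zeta$. The longitude is a product of commutators, so it has determinant one on every invariant subspace. Hence there is no proper non-zero invariant subspace.
\end{proof}

\end{document}
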